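\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{conj*}{Hovey--Strickland Conjecture}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\makeatletter\let\c@equation\c@theorem\makeatother
\numberwithin{equation}{section}

\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\colim}{colim}
\newcommand{\Spd}{\Sp_{K(n)}^{\mathrm{dual}}}
\newcommand{\hot}{\mathbin{\widehat{\otimes}}}
\newcommand{\unit}{\mathbf{1}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cD}{\mathcal{D}}
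\newcommand{\cO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}

\title{On the Hovey--Strickland conjecture without the period map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of the theorem of Barthel, Heard, and Naumann that the
Hovey--Strickland conjecture holds at height two and all primes. In place of
the Gross--Hopkins period map, we use only that automorphisms of a
one-dimensional formal group commute in characteristic zero. The passage from
invariant ideals to thick tensor-ideals is carried out by hand. As a
supplement, we combine this method with two classical results from
ramification theory to obtain a new proof of the conjecture at every height.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
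\tableofcontents

\section{Introduction}

By the theorem of Hopkins and Smith \cite{HSm}, the thick subcategory generated
by a finite $p$-local spectrum depends only on its chromatic type. Hovey and
Strickland \cite[Section 12]{HS} predicted that the same invariant governs the
category $\Spd$ of dualizable $K(n)$-local spectra. For $0\le j\le n$, let
$\cD_j\subseteq\Spd$ be the thick tensor-ideal generated by $L_{K(n)}F(j)$,
where $F(j)$ is a finite spectrum of type $j$, and put $\cD_{n+1}=(0)$.

\begin{conj*}
The thick tensor-ideals of $\Spd$ are precisely
$\cD_0\supsetneq\cD_1\supsetneq\dots\supsetneq\cD_{n+1}$.
\end{conj*}

The purpose of this note is to give an elementary proof of the main result of
Barthel, Heard, and Naumann \cite{BHN}:

\begin{thma}[Theorem \ref{thm:two}]
For $n=2$ and every prime $p$, the Hovey--Strickland Conjecture is true, and
the Balmer spectrum of $\Sp_{K(2)}^{\mathrm{dual}}$ is the chain
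$\{\cD_1,\cD_2,\cD_3\}$.
\end{thma}

\subsection*{Invariant ideals and automorphisms of formal groups}

As in \cite{BHN}, the theorem is deduced from a classification of the radical
ideals of the Lubin--Tate ring that are invariant under the Morava stabilizer
group $\bS_n$, a problem which goes back to Chai \cite{Chai}. At height two,
the issue is to exclude finite orbits of points of characteristic zero. In
\cite{BHN} this is done by sending the orbit to the projective line along the
rigid analytic period map of Gross and Hopkins \cite{GH}, and computing with
the action there.

We look at the stabilizer of the point instead. Its elements lift to
automorphisms of a one-dimensional formal group in characteristic zero, so
they commute. But $\bS_2$ is open in a quaternion algebra, and so has no
abelian subgroup of finite index. Apart from Weierstrass preparation, this is
all the arithmetic that Theorem A requires.

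On the topological side, \cite{BHN} computes the Balmer spectrum of compact
modules over Morava $E$-theory using \cite{DS} and descends by means of
\cite{Bal18}. We need only one consequence of this, Proposition
\ref{prop:support}, and we prove it directly. No result of \cite{BHN} is used.
The proof of Theorem A occupies Sections \ref{sec:lt}--\ref{sec:two}.

\subsection*{Higher heights}

The conjecture was recently established for all $n$ by Ma \cite{Ma} and by
OpenAI \cite{OAI}. Ma also reports an independent proof by Ningyi Li, which we
have not seen. Both \cite{Ma} and \cite{OAI} treat primes of characteristic
zero, the only ones in question at height two, with the period map, and both
quote \cite{BHN} for the topology. In characteristic $p$ they prove density
theorems for orbits, using formal rigidity and vector bundles on the
Fargues--Fontaine curve. In Section \ref{sec:higher}, which plays no role in
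Theorem A, we recover their classification without these tools:

\begin{thmb}[Theorem \ref{thm:all}]
For all $n$ and $p$, every prime ideal of the Lubin--Tate ring that is
invariant under an open subgroup of $\bS_n$ has the form
$(p,u_1,\dots,u_{j-1})$ with $0\le j\le n$. Hence the Hovey--Strickland
Conjecture is true at all heights.
\end{thmb}

An induction on the height reduces this to invariant curves. On an unexpected
invariant curve, a maximal torus of $\bS_n$ would act with too little
ramification for an abelian group.

\subsection*{Acknowledgements of earlier work}

The strategy of classifying supports by invariant ideals is that of
\cite{BHN}. Section \ref{sec:support} streamlines the tensor-nilpotence method
of Hopkins \cite{Hop} and Neeman \cite{Nee}, as developed in
\cite{Mat15,DS,Bal18}, and claims no new idea. The two facts behind Section
\ref{sec:two} are classical: commutativity is in Lubin \cite{Lub}, and the
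description of stabilizers goes back to Lubin and Tate \cite{LT}. What appears
to be new is their application to this problem.

In Section \ref{sec:higher}, the ring comparing adjacent heights is Torii's
\cite{Tor}, and the length count is modelled on Fontaine's argument for
admissible representations. Growth estimates for lifting endomorphisms go back
to Keating \cite{Kea88}. Applying endomorphisms to a Tate vector inside the
universal cover is also a step in \cite{Ma,OAI}. We have not seen the reduction
to invariant curves, or the use of Wintenberger's theorem, elsewhere.

\section{Recollections on Lubin--Tate theory}\label{sec:lt}

Let $k\supseteq\F_{p^n}$ be a finite field with Witt ring $W$, and let $H_n$
be the Honda formal group law of height $n$ over $k$. Its endomorphism ring is
the maximal order $\cO_D$ in a central division algebra $D$ of dimension $n^2$
over $\Q_p$, and $\bS_n=\cO_D^\times$.

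By \cite{LT}, $H_n$ has a universal deformation $\Gamma$ over
$R_n=W[\![u_1,\dots,u_{n-1}]\!]$. Put $u_0=p$ and $I_j=(u_0,\dots,u_{j-1})$ for
$0\le j\le n$, and let $I_{n+1}=R_n$. The parameters are chosen so that
\[
[p]_\Gamma(y)\equiv u_jy^{p^j}\pmod{I_j,\ y^{p^j+1}}\qquad(0\le j<n).
\]
Thus, for $j\le n$, the ideal $I_j$ is generated by the coefficients of
$[p]_\Gamma$ in degrees below $p^j$, and depends only on the isomorphism class
of $\Gamma$.

The group $\bS_n$ acts continuously on the $W$-algebra $R_n$, preserving each
$I_j$. The action of $g$ is characterized by the existence of an isomorphism
$\tilde g\colon g_*\Gamma\to\Gamma$ that reduces to $g$.

\begin{lemma}\label{lem:lift}
Let $x\colon R_n\to A$ be a local homomorphism of local rings. If $g\in\bS_n$
satisfies $x\circ g=x$, then $g$ lifts to an automorphism of $x_*\Gamma$.
\end{lemma}
\begin{proof}
The isomorphism $x_*\tilde g$ has source $x_*g_*\Gamma=x_*\Gamma$.
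\end{proof}

\begin{definition}
An ideal of $R_n$ is \emph{stable} if it is invariant under some open subgroup
of $\bS_n$.
\end{definition}

\section{Dualizable \texorpdfstring{$K(n)$}{K(n)}-local spectra and their supports}
\label{sec:support}

\subsection{Background}

In this section $k=\F_{p^n}$, and $E$ is Morava $E$-theory, a commutative ring
spectrum with $E_*=R_n[u^{\pm1}]$ on which $\bS_n$ acts, inducing the above
action on $E_0=R_n$. We denote the $K(n)$-local smash product by $\hot$ and its
unit by $\unit$. For $X\in\Spd$, let $X^*$ be its dual, let $\langle X\rangle$
be the thick tensor-ideal of $\Spd$ that it generates, and put $E_X=E\hot X$.
We use three standard facts.
\begin{enumerate}
\item The assignment $X\mapsto E_X$ is an exact symmetric monoidal functor from
$\Spd$ to compact $E$-modules \cite[Proposition 10.11]{Mat16}; compare
\cite[Theorem 8.6]{HS}. In particular, $\pi_*E_X$ is finitely generated over
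$E_*$.
\item (Hopkins--Ravenel) The thick tensor-ideal generated by $E$ in the
category of all $K(n)$-local spectra contains $\unit$; see
\cite[Chapter 8]{Rav} and \cite[Proposition 10.10]{Mat16}.
\item For $0\le j\le n$ one can choose $F(j)$ with
$E_*F(j)\cong E_*/(u_0^{a_0},\dots,u_{j-1}^{a_{j-1}})$ for some $a_i\ge1$
\cite[Section 4]{HS}. For $j\le 2$, take $S^0$, $S^0/p$, and the cofiber of an
Adams self-map. By \cite{HSm}, all finite type $j$ spectra generate the same
thick subcategory, so the choice does not affect $\cD_j$.
\end{enumerate}

For an $E$-module $N$, let
$\supp N=\{\fp\in\Spec E_0\mid(\pi_*N)_\fp\ne0\}$, and for $X\in\Spd$ write
$\supp X=\supp E_X$. By (1), $\supp X$ is the zero locus of the annihilator of
$\pi_*E_X$ in $E_0$. This ideal is stable, because $\bS_n$ acts semilinearly on
$\pi_*E_X$. By (3), we have $\supp L_{K(n)}F(j)=V(I_j)$.

\subsection{Supports determine thick tensor-ideals}

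We write $\otimes$ for the ordinary, uncompleted tensor product of $E$-modules.

\begin{lemma}\label{lem:nonzero}
Let $M$ be a compact $E$-module and $N$ a non-zero $E$-module with
$\supp N\subseteq\supp M$. Then $M\otimes N\ne0$.
\end{lemma}
\begin{proof}
Let $\fp$ be minimal in $\supp N$. Choose $x_1,\dots,x_r\in\fp$ forming a
regular system of parameters of $(E_0)_\fp$, and set
$Q=E_\fp\otimes E/x_1\otimes\dots\otimes E/x_r$. Then $\pi_*Q$ is the graded
field $(E_*/\fp)_\fp$.

By minimality, $\pi_*N_\fp$ is non-zero and $\fp$-power torsion. Thus $x_1$ is
not injective on it, and $\pi_*(N_\fp/x_1)$ is again non-zero and $\fp$-power
torsion. Repeating this gives $Q\otimes N\neq0$. Similarly, $\pi_*M_\fp$ is
non-zero and finitely generated, so $x_1$ is not surjective on it by Nakayama's
lemma, and repeating this gives $Q\otimes M\ne0$.

Since $\pi_1(E/x_i)=0$, the restriction $[E/x_i,E/x_i]_E\to\pi_0(E/x_i)$ is
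injective. Hence multiplication by $x_i$ on $E/x_i$ is null, and the unit map
$E/x_i\to E/x_i\otimes E/x_i$ has a retraction. Tensoring these, the unit map
$Q\to Q\otimes Q$ has a retraction. Therefore every class in
$\pi_d(Q\otimes M)$ extends to a map $\Sigma^dQ\to Q\otimes M$. It follows that
$\pi_*(Q\otimes M)$ is a vector space over $\pi_*Q$, and a basis exhibits
$Q\otimes M$ as a non-empty sum of suspensions of $Q$. So $Q\otimes M\otimes N$
is a non-empty sum of suspensions of $Q\otimes N\ne0$.
\end{proof}

\begin{proposition}\label{prop:support}
If $X,Y\in\Spd$ satisfy $\supp Y\subseteq\supp X$, then $Y\in\langle X\rangle$.
\end{proposition}
\begin{proof}
Let $f\colon\unit\to C$ be the cofiber of the evaluation $X^*\hot X\to\unit$,
and let $f^m\colon\unit\to C^m$ be its $m$th tensor power. Evaluation becomes a
split epimorphism after tensoring with $X$, so $f\hot X=0$. The fiber of $f^m$
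is an iterated extension of the objects $X^*\hot X\hot C^i$ with $i<m$, and so
lies in $\langle X\rangle$. If $f^m\hot Y=0$, then $Y$ is a retract of
$\mathrm{fib}(f^m)\hot Y$. It therefore suffices to find such an $m$.

In the category of all $E$-modules, form the telescope of $f$,
\[
N=\colim\bigl(E_Y\to E_C\otimes E_Y\to E_C^{\otimes2}\otimes E_Y\to\cdots\bigr).
\]
Then $\supp N\subseteq\supp Y\subseteq\supp X$, while $E_X\otimes N=0$ because
$f\hot X=0$. By Lemma \ref{lem:nonzero}, $N=0$. As $E_Y$ is compact, we get
$f^m\hot Y\hot E=0$ for some $m$.

Now consider the class of $K(n)$-local spectra $Z$ such that
$f^m\hot Y\hot Z=0$ for some $m$. It is closed under shifts, retracts, and
tensoring with any object. It is also closed under extensions. Indeed, let
$Z'\to Z\to Z''$ be a cofiber sequence in which $m=a$ works for $Z'$ and $m=b$
works for $Z''$. Then $f^b\hot Y\hot Z$ factors through $C^b\hot Y\hot Z'$, on
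which $f^a$ vanishes, so $m=a+b$ works for $Z$. This class contains $E$, and
hence contains $\unit$ by (2).
\end{proof}

\begin{proposition}\label{prop:classify}
Suppose that $I_0,\dots,I_{n+1}$ are the only stable radical ideals of $E_0$.
Then the Hovey--Strickland Conjecture holds at height $n$, and the Balmer
spectrum of $\Spd$ is $\{\cD_1,\dots,\cD_{n+1}\}$, with
$\overline{\{\cD_j\}}=\{\cD_i\mid i\ge j\}$.
\end{proposition}
\begin{proof}
The objects supported in $V(I_j)$ form a thick tensor-ideal. By Proposition
\ref{prop:support}, it is generated by any object with support exactly
$V(I_j)$. So it equals $\cD_j$, and the $\cD_j$ form a strictly decreasing
chain. By hypothesis, every support is one of the $V(I_j)$. Given a thick
tensor-ideal $\mathcal C$, choose $X\in\mathcal C$ with $\supp X=V(I_j)$ and
$j$ minimal. Then
$\mathcal C\subseteq\cD_j=\langle X\rangle\subseteq\mathcal C$.

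Suppose that $X\hot Y\in\cD_j$. Since the ideals form a chain, we may assume
$X\in\langle Y\rangle$, so that $X\hot X\in\cD_j$. As $X$ is a retract of
$X\hot X^*\hot X$, it lies in $\cD_j$. Thus every proper ideal is prime.
Finally, the closure of a prime consists of the primes contained in it
\cite[Proposition 2.9]{Bal05}.
\end{proof}

\section{The case \texorpdfstring{$n=2$}{n=2}}\label{sec:two}

We now prove Theorem A in the following form.

\begin{theorem}\label{thm:two}
The stable radical ideals of $R_2=W[\![u_1]\!]$ are $(0)$, $(p)$, $(p,u_1)$,
and $R_2$. Consequently, the conclusions of Proposition \ref{prop:classify}
hold for $n=2$ and every prime $p$.
\end{theorem}

The essential step is that there are no finite orbits in characteristic zero.

\begin{proposition}\label{prop:orbit}
Let $n\ge2$, and let $J\subseteq R_n$ be a stable ideal such that
$(R_n/J)[1/p]$ is finite-dimensional over $\Q_p$. Then $J$ contains a power of
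$p$.
\end{proposition}
\begin{proof}
Suppose not. Then the set of $W$-algebra maps $R_n/J\to\overline{\Q}_p$ is
finite and non-empty, and it is permuted by an open subgroup $U\subseteq\bS_n$.
Let $x$ be one of these maps and $U_x\subseteq U$ its stabilizer, a subgroup of
finite index.

By Lemma \ref{lem:lift}, every element of $U_x$ lifts to an automorphism of
$x_*\Gamma$ over the local ring $x(R_n)$. Over $\overline{\Q}_p$, the logarithm
identifies $x_*\Gamma$ with the additive group, whose automorphisms are
scalars. So the lifts commute, and therefore $U_x$ is abelian.

The $\Q_p$-span of $U_x$ is thus a commutative subalgebra of $D$, and in
particular a proper subspace. Hence $U$ is covered by finitely many proper
subspaces of $D$, one for each coset of $U_x$. This is impossible, since $U$ is
open in $D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:two}]
Let $J\ne(0)$ be a stable radical ideal. By Weierstrass preparation, $J$
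contains $p^aP$ for some $a\ge0$ and some distinguished polynomial $P$. Since
$R_2/(P)$ is finite over $W$, Proposition \ref{prop:orbit} applies and gives
$p\in J$. So $J/(p)$ is a radical ideal of the discrete valuation ring
$k[\![u_1]\!]$, that is, one of $(0)$, $(u_1)$, and $(1)$.
\end{proof}

\section{Higher heights}\label{sec:higher}

This section is a supplement, in which we prove Theorem B.

\begin{theorem}\label{thm:all}
For every $n\ge1$, the stable prime ideals of $R_n$ are $I_0,\dots,I_n$.
\end{theorem}

The stabilizer of an ideal is closed in $\bS_n$, so the finitely many minimal
primes over a stable ideal are again stable. Since the $I_j$ form a chain, the
theorem therefore implies the hypothesis of Proposition \ref{prop:classify}. By
faithful flatness we may enlarge $k$, and we assume that it contains $\F_{p^m}$
for all $m\le n$.

\subsection{Stable curves}

We write $v$ for the $t$-adic valuation.

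\begin{theorem}[Wintenberger]\label{thm:win}
Let $k'$ be a finite field and $A$ a closed abelian subgroup of
$\Aut_{k'}k'(\!(t)\!)$, with normalized Haar measure $dg$. Then
$\int_Av(gt-t)\,dg=\infty$.
\end{theorem}

This is a restatement of results of \cite{Win}; see \cite[Corollary 1.2 and
Section 2]{Kea09}. Namely, $A$ with its lower ramification filtration is
isomorphic to the Galois group of a totally ramified abelian extension of a
local field. Such an extension is arithmetically profinite, so its Herbrand
function $\phi$ is unbounded, and
$\lim_{x\to\infty}\phi(x)=\int_A(v(gt-t)-1)\,dg$.

\begin{proposition}\label{prop:curve}
Let $n\ge2$. If $\fp$ is a stable prime with $\dim R_n/\fp=1$, then
$\fp=I_{n-1}$.
\end{proposition}
\begin{proof}
If $p\notin\fp$, then $R_n/\fp$ is finite over $W$, contrary to Proposition
\ref{prop:orbit}. So the normalization of $R_n/\fp$ is $k'[\![t]\!]$ with $k'$
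finite, and an open subgroup $U\subseteq\bS_n$ acts on it continuously and
$k'$-linearly. Let $h\ge1$ be the least index with $u_h\notin\fp$. If $h=n-1$,
then $\fp\supseteq I_{n-1}$ and we are done. Assume that $d=n-h\ge2$.

\emph{Step 1: a bound on the action.}
Let $\fn$ be the maximal ideal of the valuation ring of a completed algebraic
closure of $k'(\!(t)\!)$. The universal cover $\widetilde\Gamma$ is the
$\Q_p$-vector space of sequences $\xi=(\xi_0,\xi_1,\dots)$ in $\Gamma(\fn)$
with $[p]\xi_{i+1}=\xi_i$. For every $M\ge1$, reduction gives an isomorphism
\[
\widetilde\Gamma\cong\varprojlim_{[p]}\Gamma(\fn/(t^M)).
\]
Indeed, since $v([p]y)\ge pv(y)$, an inverse is given by choosing arbitrary
lifts $\hat\xi_i$ and forming $\lim_j[p]^j\hat\xi_{i+j}$; compare
\cite[Proposition 3.1.3]{SW}. As $\Gamma\equiv H_n$ modulo $t$, the case $M=1$
makes $\widetilde\Gamma$ a $D$-vector space.

The formal group $\Gamma$ has height $n$ modulo $t$ and height $h$ over
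$k'(\!(t)\!)$. Hence its Tate module $T=\{\xi\mid\xi_0=0\}$ is free of rank $d$
over $\Z_p$, and $T_\Q=T[1/p]$ consists of the $\xi$ with $\xi_0$ torsion. Fix
$0\ne\xi\in T$, and for $a\in D$ put $w(a)=v((a\xi)_0)\in(0,\infty]$. We claim
that
\begin{equation}\label{eq:bound}
v(gt-t)\le w(g-1)\qquad\text{for all }g\in U.
\end{equation}
If $gt\equiv t$ modulo $t^M$, then $g$ lifts to an automorphism of $\Gamma$
modulo $t^M$ by Lemma \ref{lem:lift}. Acting termwise on sequences modulo
$t^M$, this lift induces the action of $g$ on $\widetilde\Gamma$. Since
$\xi_0=0$, we get $((g-1)\xi)_0=(g\xi)_0\equiv0$ modulo $t^M$, as claimed.

\emph{Step 2: the choice of a torus.}
The algebra $D$ contains an unramified and a totally ramified field of degree
$n$, and these meet in $\Q_p$. Since $d\ge2$, one of them, say $L$, satisfies
$T_\Q\not\subseteq L\xi$. Then $L_0=\{a\in L\mid a\xi\in T_\Q\}$ has dimension
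at most $d-1$. Choose a $\Q_p$-linear complement $L_1\subseteq L$. Its
dimension is at least $h+1$.

\emph{Step 3: $w$ is integrable near $0\in L$.}
The function $w$ is invariant under translation by the lattice
$\Lambda_0=\{a\in L\mid a\xi\in T\}$ of $L_0$, and it is finite on
$L_1\setminus\{0\}$. The sets $\{a\in L\mid w(a)\ge M\}$ are $\Z_p$-submodules
that span $L$. They are therefore open, and $w$ is locally constant where it is
finite.

Put $e=v(u_h)$ and choose a lattice $\Lambda_1\subset L_1$ on which $w>e$. On
the compact set $\Lambda_1\setminus p\Lambda_1$, the function $w$ is bounded,
say by $c$. For $v(y)>e$ we have $v([p]y)=p^hv(y)+e$, so
$w(pa)+e\le p^h(w(a)+e)$ for $a\in\Lambda_1$. Hence $w\le(c+e)p^{hN}$ on
$p^N\Lambda_1\setminus p^{N+1}\Lambda_1$, a set of relative measure at most
$p^{-(h+1)N}$ in $\Lambda_1$. Summing over $N\ge0$ shows that $w$ is integrable
on $\Lambda_0\oplus\Lambda_1$.

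For large $s$ we have $p^s\cO_L\subseteq\Lambda_0\oplus\Lambda_1$ and
$A=1+p^s\cO_L\subseteq U$. The additive Haar measure of $L$ restricts to a Haar
measure on $A$, so \eqref{eq:bound} gives $\int_Av(gt-t)\,dg<\infty$. This
contradicts Theorem \ref{thm:win} for the image of $A$ in
$\Aut_{k'}k'(\!(t)\!)$.
\end{proof}

\subsection{Lowering the height}

Let $n\ge2$ and $m=n-1$. The localization $S=(R_n)_{I_m}$ has residue field
$\kappa=k(\!(u_m)\!)$, over which $\Gamma$ has height $m$. We need the
following result of \cite{Gro}; see also \cite{Tor}.

\begin{theorem}[Gross]
The scheme of isomorphisms $\Gamma_\kappa\to H_m$ is the spectrum of a totally
ramified Galois extension $\lambda$ of $\kappa$ with group $\bS_m$.
\end{theorem}

Let $\varphi\colon\Gamma_\lambda\to H_m$ be the universal isomorphism. The
group $\bS_m$ acts on $\lambda$ by $s_*\varphi=s^{-1}\circ\varphi$, and the
action of $\bS_n$ on $\kappa$ extends to $\lambda$ by
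$g_*\varphi=\varphi\circ\tilde g$.

\begin{lemma}\label{lem:fixed}
For every open subgroup $U\subseteq\bS_n$, we have $\lambda^U=k$.
\end{lemma}
\begin{proof}
If $\kappa^U\ne k$, then $U$ fixes a non-zero $z\in\kappa$ of positive
valuation. As $\kappa$ is finite over $k(\!(z)\!)$, some open subgroup acts
trivially on $k[\![u_m]\!]$. By Lemma \ref{lem:lift}, the image of
$\End(\Gamma_{k[\![u_m]\!]})\to\cO_D$ then has $\Z_p$-rank $n^2$. But the
source embeds in $\End(\Gamma_\lambda)$, which has rank $m^2$. Thus
$\kappa^U=k$. An element of $\lambda^U$ has a $U$-invariant minimal polynomial
over $\kappa$, so it is algebraic over $k$. It lies in $k$ because
$\lambda/\kappa$ is totally ramified.
\end{proof}

Let $B$ be the inverse limit over $r$ of the unique ind-\'etale
$S/I_m^r$-algebras lifting $\lambda$. It is a complete Noetherian local ring,
faithfully flat over $S$, with maximal ideal $\fm=I_mB$ and residue field
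$\lambda$. Both group actions lift to $B$, that of $\bS_m$ being $S$-linear.
The pair $(\Gamma_B,\varphi)$ is a deformation of $H_m$, and by \cite{LT} it is
classified by a unique local $W$-algebra map
\[
\iota\colon R_m\longrightarrow B.
\]
By uniqueness, $\iota$ is $\bS_m$-equivariant. Its image is fixed by $\bS_n$,
because $\tilde g$ is an isomorphism of deformations
$(g_*\Gamma_B,g_*\varphi)\cong(\Gamma_B,\varphi)$. For $j\le m$, the ideals
$I_j$ of $R_m$ and of $R_n$ generate the same ideal of $B$, by their
description in terms of the $p$-series.

\begin{lemma}\label{lem:descent}
If an ideal $J\subseteq B$ is invariant under an open subgroup
$U\subseteq\bS_n$, then $J=\fa B$ for $\fa=\iota^{-1}(J)$.
\end{lemma}
\begin{proof}
Write $\ell$ for length. A $B$-module $M$ of finite length with a semilinear
$U$-action satisfies $\ell_{R_m}(M^U)\le\ell_B(M)$. To see this, use the
$\fm$-adic filtration and left exactness to reduce to a $\lambda$-vector space.
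There, invariant vectors that are independent over $\lambda^U=k$ are
independent over $\lambda$, since a shortest relation with one coefficient
equal to $1$ has invariant coefficients.

Suppose first that $J$ contains a power of $\fm$. The maximal ideal of $R_m$
generates $\fm$, and $R_m/\fa$ embeds in $(B/J)^U$. Hence
\[
\ell_B(B/\fa B)\le\ell_{R_m}(R_m/\fa)\le\ell_{R_m}\bigl((B/J)^U\bigr)
\le\ell_B(B/J),
\]
and so $\fa B=J$. In general, the ideals $\fa_r=\iota^{-1}(J+\fm^r)$ decrease
to $\fa$. Since $R_m$ is compact, for each $s$ there is an $r$ with
$\fa_r\subseteq\fa+I_m^s$. By the first case,
$J\subseteq\fa_rB\subseteq\fa B+\fm^s$, and Krull's intersection theorem gives
$J=\fa B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:all}]
We use induction on $n$. For $n=1$ the ring $R_1=W$ has no other primes. Let
$n\ge2$, and let $\fp\ne I_n$ be a stable prime.

Choose $\fq\supseteq\fp$ maximal among the stable primes different from $I_n$,
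and let $h$ be the least index with $u_h\notin\fq$. The proper ideal
$\fq+(u_h)=\fq+I_{h+1}$ is stable, so its only minimal prime is $I_n$. By the
principal ideal theorem, $\dim R_n/\fq=1$. Proposition \ref{prop:curve} now
shows that $\fp\subseteq\fq=I_m$.

The proper ideal $\fp B$ is invariant under $\bS_m$ and under an open subgroup
of $\bS_n$. By Lemma \ref{lem:descent}, it is generated by the
$\bS_m$-invariant ideal $\fa=\iota^{-1}(\fp B)$ of $R_m$. By induction,
$\sqrt\fa=I_j$ for some $j\le m$. Thus $\fp B$ and $I_jB$ have the same
radical. Since $B$ is faithfully flat over $S$, we conclude that $\fp=I_j$.
\end{proof}

\end{document}
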